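\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\K{\mathcal K}
\newcommand\htop{h_{\rm top}}
\newcommand\rot{\operatorname{rot}}
\newcommand\Fix{\operatorname{Fix}}
\newcommand\inte{\operatorname{int}}
\newcommand\id{\mathrm{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Analytic minimal diffeomorphisms of positive entropy]
{Real-analytic minimal diffeomorphisms of positive entropy in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

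\begin{abstract}
We construct real-analytic minimal diffeomorphisms of $S^1\times S^2$ with
positive topological entropy. Herman gave such an example in dimension four and
Katok showed that there is none on a surface, so this settles the one remaining
dimension. The entropies obtained are dense in $(0,\infty)$. Suspension gives
real-analytic minimal flows of positive entropy in dimension four, which is also
the least possible.
\end{abstract}

\maketitle

\section{Introduction}

A homeomorphism of a compact space is minimal if all its orbits are dense. For
smooth maps, the usual source of positive topological entropy is a horseshoe,
which contains periodic orbits and so prevents minimality. Herman asked whether a
diffeomorphism of positive entropy can nevertheless be minimal, or strictly
ergodic \cite[p.~141]{Ka}. This paper concerns minimality.

The answer depends on the regularity and on the dimension. Rees \cite{Re} built a
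minimal homeomorphism of the two-torus with positive entropy, and B\'eguin,
Crovisier and Le Roux \cite{BCL} obtained strictly ergodic ones. On the other
hand, Katok \cite{Ka} proved that a $C^{1+\epsilon}$ surface diffeomorphism with
positive entropy has periodic points. Herman \cite{He} then constructed a
real-analytic minimal diffeomorphism of positive entropy on a closed
four-manifold. These results of 1980 and 1981 leave dimension three undecided,
and we know of no published example there, even of class $C^2$.

We show that real-analytic examples exist in dimension three. They are skew
products on $S^1\times S^2$ over a member of an explicit family of circle
diffeomorphisms, and they are limits of skew products whose base map has a single
parabolic cycle. Over this cycle the fibre map has a sink, a source and a
horseshoe. When the cycle is destroyed, orbits become concatenations of long
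blocks spent near it, separated by transitions of bounded length. The long blocks
keep the entropy. We use the transitions to force orbits into prescribed open sets
and to rebuild the same configuration over a longer cycle. Analytic perturbations
cannot be localized, so it is essential that this configuration is defined by open
conditions and just two real equations. The equations say that one orbit goes from
the sink to the source.

The setting, the statements (Theorems~\ref{main} and~\ref{dims}) and the starting
examples are in Section~2. Section~3 contains the facts we need about the base
maps and about perturbations of the fibre maps. The theorems are proved in
Section~4.

\section{Setting and main results}

We begin with the circle maps over which the construction takes place.

\subsection{The base maps}
Identify $\T=\R/\Z$ with the unit circle by $\zeta=e^{2\pi i\theta}$, and let
\[
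b_\alpha(\zeta)=e^{2\pi i\alpha}\zeta^2\,\frac{\zeta-4}{1-4\zeta},
\qquad\alpha\in\R .
\]
This rational map preserves $\T$. Its derivative in the variable $\theta$ is
$2-15|\zeta-4|^{-2}\ge1/3$, so it is an analytic diffeomorphism of $\T$. Choose
lifts $\tilde b_\alpha=\tilde b_0+\alpha$. Their rotation number $\rot(\alpha)$ is
continuous, non-decreasing and onto $\R$. For a rational $r=p/q$ in lowest terms,
let $\alpha(r)$ be the largest $\alpha$ with $\rot(\alpha)=r$.

\begin{lemma}\label{cycle}
The map $b=b_{\alpha(r)}$ has exactly one periodic orbit $P$ in $\T$, and
$\tilde b^q(\theta)>\theta+p$ outside $P$.
\end{lemma}

\begin{proof}
An inequality $\tilde b^q(\theta)<\theta+p$ would persist for slightly larger
$\alpha$, contradicting the choice of $\alpha(r)$. So $\tilde b^q\ge\id+p$, with
equality exactly on the finite non-empty set of periodic points. Each of these is
a parabolic fixed point of $b^q$ attracting the arc on its left. That arc lies in
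an immediate basin, which is symmetric with respect to the circle. By Fatou's
theorem \cite[\S10]{Mi}, every cycle of immediate basins contains a critical point
of $b$. The critical points are the fixed points $0,\infty$ and one symmetric
pair. Hence each of our cycles of basins contains this pair, and there is only one
such cycle.
\end{proof}

A point of $\T\setminus P$ is called a \emph{phase}, and a component of
$\T\setminus P$ a \emph{gap}. Fix a gap $G$, viewed as an interval of $\R$, with
right endpoint $\theta_*$. Let $p',q'$ be the integers with $p'q-pq'=1$ and
$0\le q'<q$. Then $b^{q'}(\theta_*)$ is the left endpoint of $G$. Put
\[
\tau(n)=nq\quad(n\ge0),\qquad \tau(n)=nq-q'\quad(n<0).
\]
For $\theta\in G$ we have $b^{\tau(n)}(\theta)\to\theta_*$ as $n\to\pm\infty$.

We also attach to $r$ a distinguished orbit. For $k\ge1$ let
\[
Q_k=kq+q',\qquad r_k=\frac{kp+p'}{Q_k}=r+\frac1{qQ_k},\qquad
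b_k=b_{\alpha(r_k)} .
\]
Then $\alpha(r_k)$ decreases to $\alpha(r)$. Put $A=\tilde b^q-p$ and
$A_k=\tilde b_k^q-p$. The map $A_k$ has translation number $1/Q_k$, so it sends
each lifted periodic point of $b_k$ to the next one. Fix $\theta_0\in G$, and let
$x_k$ be the periodic point in $[\theta_0,A_k\theta_0)$. Along a subsequence,
$x_k\to x_*\in G$. \emph{We make these choices once and for all, for every
rational $r$}, and we write $O(r)$ for the $b$-orbit of $x_*$. From now on $k$
runs through this subsequence.

\subsection{A class of skew products}
By a skew product we mean a diffeomorphism
\[
F(\theta,z)=(b_\alpha(\theta),f_\theta(z))
\]
of $\T\times S^2$ whose fibre maps $f_\theta$ preserve orientation.

\begin{definition}\label{adm}
An orientation-preserving smooth diffeomorphism $g$ of $S^2$ is
\emph{admissible} if the following hold.
\begin{enumerate}
\item It has a hyperbolic fixed sink $o^+$ and a hyperbolic fixed source $o^-$,
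both with non-real eigenvalues.
\item The complement $\Lambda$ of the basin of $o^+$ and of the backward basin of
$o^-$ is a hyperbolic set with $\dim E^s=\dim E^u=1$.
\item The entropy $H=\htop(g)$ is positive, and for some $\lambda>2H$ the norms of
$Dg^n|E^s$ and $Dg^{-n}|E^u$ are $O(e^{-\lambda n})$.
\end{enumerate}
\end{definition}

In suitable positively oriented coordinates, $Dg(o^\pm)$ is multiplication by a
complex number $\mu^\pm$. Fix small closed round discs $D^\pm$ about $o^\pm$ in
these coordinates, and let $Z=S^2\setminus\inte(D^+\cup D^-)$. Then $g^{\pm1}$
contracts $D^\pm$ into its interior, and $\Lambda$ is the maximal invariant subset
of $Z$. In particular $\Lambda$ is locally maximal. By structural stability,
admissibility is a $C^1$-open condition and $H$ is locally constant. We refer to
\cite{KH} for hyperbolic theory.

Suppose that $F$ lies over $b=b_{\alpha(r)}$ and that the restriction $g$ of $F^q$
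to the fibre over $\theta_*$ is admissible. All invariant measures of $F$ live
over $P$, so
\begin{equation}\label{ent}
\htop(F)=H/q .
\end{equation}
For $\theta\in G$ and $z\in S^2$, let $z_n$ be the fibre coordinate of
$F^{\tau(n)}(\theta,z)$. We call it the \emph{position at index $n$}. The maps
$g_n:z_n\mapsto z_{n+1}$ tend to $g$ as $n\to\pm\infty$. So there is $n_0$,
locally uniform in $\theta$ and $f$, such that $g_n^{\pm1}$ contracts $D^\pm$ into
its interior for $|n|\ge n_0$.

According to their future, the points over $\theta$ fall into three sets:
\begin{itemize}
\item the open set $B^+(\theta)$ of points with $z_n\in D^+$ for large $n$; these
satisfy $z_n\to o^+$;
\item the single point $s(\theta)$ with $z_n\in D^-$ for all $n\ge n_0$; it
satisfies $z_n\to o^-$;
\item the set $W^s(\theta)$ of points with $z_n\in Z$ for large $n$; these
approach $\Lambda$.
\end{itemize}
According to their past, they fall in the same way into the open set $B^-(\theta)$
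of points coming from $o^-$, the single point $u(\theta)$ coming from $o^+$, and
the set $W^u(\theta)$ of points coming from $\Lambda$. We transport these objects
by $F$ to all phases. They do not depend on the choice of $G$.

\begin{definition}
A phase $\theta$ is
\begin{itemize}
\item \emph{critical} if $u(\theta)=s(\theta)$;
\item \emph{regular} if $u(\theta)\in B^+(\theta)$ and $s(\theta)\in B^-(\theta)$;
\item \emph{absorbing} if $B^+(\theta)\cup B^-(\theta)=S^2$.
\end{itemize}
\end{definition}

These properties depend only on the orbit of $\theta$. The last two can be checked
in finite time, so they are open in $(\theta,f)$.

\begin{definition}
The class $\K$ consists of the real-analytic skew products over some
$b_{\alpha(r)}$, $r\in\mathbb Q$, for which $g$ is admissible, the orbit $O(r)$ is
critical, and there is an absorbing phase.
\end{definition}

\subsection{Minimal diffeomorphisms of positive entropy}

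\begin{theorem}\label{main}
Let $F\in\K$ and $\varepsilon>0$. Arbitrarily close to $F$, uniformly on a complex
neighbourhood of $\T\times S^2$, there is a real-analytic minimal skew product
$F_\infty$ with
\[
|\htop(F_\infty)-\htop(F)|\le\varepsilon .
\]
The topological entropies of the real-analytic minimal diffeomorphisms of
$\T\times S^2$ are dense in $(0,\infty)$.
\end{theorem}

\begin{theorem}\label{dims}
There is a real-analytic minimal diffeomorphism of positive topological entropy on
some closed $d$-manifold if and only if $d\ge3$. There is a real-analytic minimal
flow of positive topological entropy on some closed $d$-manifold if and only if
$d\ge4$.
\end{theorem}

We now compare the construction with earlier work.

Herman's example \cite{He} is a skew product over a rotation, with fibre a compact
quotient of $SL(2,\mathbb R)$. Its fibre maps are translations, and its entropy
comes from the Lyapunov exponent of a matrix cocycle. That mechanism uses a
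three-dimensional fibre. Here the fibre maps are nonlinear and the entropy comes
from horseshoes in the approximating maps. In dimension three, Lin and Tian
\cite{LT} recently built $C^\infty$ diffeomorphisms whose entropy is carried by an
isolated minimal Cantor set. Those maps have fixed points, and their construction
uses smooth functions with prescribed zero sets.

Several of our ingredients have a history. Obtaining minimality through periodic
approximations goes back to Anosov and Katok \cite{AK} and to Fathi and Herman
\cite{FH}. Passing from one parabolic circle map to the next is Arnold's method
\cite{Ar}, and the limit maps of Lemma~\ref{lav} are those of Lavaurs \cite{La}.
Critical phases are analogous to the critical points of Young \cite{Y2} and to the
sink--source orbits of J\"ager \cite{Ja1}; related mechanisms give minimality for
circle fibres \cite{Bj,Ja2}, where the entropy is zero. The use of small
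dimension to avoid tangencies is an idea of Palis and Takens \cite{PT}. Finally,
we use the following theorem of Yomdin and Newhouse \cite{Yo,Ne}:
\begin{equation}\label{usc}
\text{$\htop$ is upper semicontinuous on the $C^\infty$ diffeomorphisms of a
closed manifold.}
\end{equation}

\begin{remark}
An absorbing phase covers the fibre by two open discs, which is why the fibre is a
sphere. We make no claim about analytic examples on $\T^3$ or $S^3$, or about
unique ergodicity.
\end{remark}

\subsection{Examples of maps in $\K$}\label{ex}
We check that $\K$ contains maps of entropy $(j\log2)/q$ for all $j,q\ge1$.

Let $g_0$ be Smale's horseshoe map of $S^2$, with one sink, one source and two
affine branches of rates $5$ and $1/5$. Twist it radially near the sink and near
the source so that the rotation angles there are irrational multiples of $\pi$.
Since $\log5>2\log2$, the map $g=g_0^j$ is admissible, with $H=j\log 2$. Take $r$
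with denominator $q$. The group of orientation-preserving diffeomorphisms of $S^2$
is connected, so there is a smooth loop $f_\theta$ equal to $g$ at $\theta_*$ and
to the identity at the other points of $P$.

Choose a phase $y\notin O(r)$, and small arcs about $x_*$ and $y$ whose union
meets each orbit at most once. Replace $f_\theta$ by $f_\theta\circ\kappa_\theta$,
where $\kappa_\theta=\id$ outside these arcs. On the arcs, $u$ and $B^-$ are
unchanged, while $s$ and $B^+$ are replaced by their preimages under
$\kappa_\theta$. If $\kappa_y$ sends the complement of a disc in $B^-(y)$ into
$B^+(y)$, then $y$ becomes absorbing. We let $\kappa$ depend smoothly on a small
parameter $t\in\R^2$, in such a way that $u(x_*)-s(x_*)=t$ in a chart.

Approximate this smooth family in $C^1$ by a real-analytic one, using polynomial
approximation in $\R^3$ and radial projection. Admissibility and the absorbing
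phase persist. By Brouwer's theorem, $u(x_*)=s(x_*)$ for some $t$. The
corresponding map is in $\K$, and its entropy is given by \eqref{ent}.

\section{Basic properties of the base maps. Perturbations of the fibre maps}

Section~\ref{ret} describes the maps $b_k$ for large $k$. In the rest of the
section the base map $b=b_{\alpha(r)}$ is fixed, and $F$ is an analytic skew
product over $b$ with $g$ admissible. Section~\ref{pol} introduces the
perturbations we allow, Section~\ref{lam} shows that regularity and transversality
can be obtained without losing a critical phase, and Section~\ref{aimsec} uses a
critical phase to send orbits to chosen points.

\subsection{Limits of return maps}\label{ret}
Put $T=\tilde b^{q'}-p'$, $T_k=\tilde b_k^{q'}-p'$, and
\[
R_k=T_kA_k^k=\tilde b_k^{Q_k}-(kp+p'),\qquad
G_k=(x_k,A_kx_k),\qquad J=(x_*,Ax_*).
\]
The interval $G_k$ is a gap of $b_k$, it converges to $J$, and $R_k$ is the return
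map to it. Every non-periodic orbit of $b_k$ meets $G_k$ in one increasing
$R_k$-orbit.

\begin{lemma}\label{lav}
\begin{enumerate}
\item The maps $R_k$ converge locally uniformly on $G$ to an analytic
diffeomorphism $R\ge\id$. It fixes the endpoints of $J$ and has finitely many
fixed points in $\bar J$.
\item Let $S$ be a Hausdorff limit of closures of $R_k$-orbits in $G_k$. Then $S$
consists of $\Fix R\cap\bar J$ and exactly one $R$-orbit in each component of
$J\setminus\Fix R$.
\item Let $y_1<y_2<Ry_1$ be points of $J$, and let $S_1,S_2$ be limits, along the
same subsequence, of the closures of their $R_k$-orbits. Then
$S_1\cap S_2\subset\Fix R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The gap to the right of $\theta_*$ is $T^{-1}G$. Let $\Phi:G\to\R$ and
$\Psi:\R\to T^{-1}G$ be the attracting Fatou coordinate and the repelling Fatou
parametrization, so that $\Phi A=\Phi+1$ and $\Psi(\cdot+1)=A\Psi$. In the
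variable $\zeta$, the map $\Phi$ extends holomorphically to the immediate basin
$\Omega\supset G$, and $\Psi$ extends meromorphically to $\C$ \cite[\S10]{Mi}.

By distortion we mean the oscillation of the logarithm of the derivative. As
$N\to\infty$, the distortions of $\Phi$ on $A^N\bar J$ and of $\Psi^{-1}$ on
$A^{-N}T^{-1}\bar J$ tend to $0$, because both derivatives are asymptotic to
$1/(A-\id)$ at $\theta_*$. The map $A_k^{k-2N}$ sends $A_k^NG_k$ onto
$A_k^{-N}T_k^{-1}G_k$ through disjoint intervals lying between these two. Its
distortion is at most a constant times their total length, so it is small when $N$
and then $k$ are large. Hence $\Psi^{-1}A_k^k\Phi^{-1}$ has distortion tending to
$0$ on $\Phi(G_k)$. This interval and its image converge to intervals of length
$1$. So the map converges to a translation by some $\sigma$. Since $R_k$ commutes
with $A_k$, we get $R_k\to R=T\Psi(\Phi+\sigma)$ locally uniformly on $G$.

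If $R$ were the identity, then $b^{q'}\Psi(\Phi+\sigma)=\id$ on $\Omega$ by
analytic continuation. But $\Omega$ contains a critical point of $b^q$, and
$\Phi'$ vanishes there. So the analytic map $R$ is not the identity, and (1)
follows.

(2) The set $S$ is closed and $R$-invariant. For $y\in J$ and large $k$, the
interval $[y,R_ky]$ contains a point of the $k$-th orbit, so $S$ meets $[y,Ry]$.
Conversely, there is no point of an $R_k$-orbit between two consecutive ones. So
$S$ misses $(y,Ry)$ whenever $y\in S$.

(3) The $b_k$-iterates of $(y_1,R_ky_1)$ are pairwise disjoint. So all iterates of
$b_k$ have uniformly bounded distortion on this interval. Thus $R_k^iy_2$ divides
$[R_k^iy_1,R_k^{i+1}y_1]$ in a ratio bounded away from $0$ and $\infty$,
uniformly in $i\in\Z$ and $k$. With (2), this gives (3).
\end{proof}

A piece of orbit of a skew product over $b_k$, from a point $\theta\in\bar G_k$ to
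$R_k\theta$, will be called a \emph{round}. Its two ends are \emph{visits}. We
number positions around a visit by the same function $\tau$ as before. Since
$\tau(n)-\tau(n-k)=Q_k$ for $0\le n<k$, a round has $k$ steps, and index $n$ from
its start is index $n-k$ from its end. For $N\le n\le k-N$, the base point lies
between $A_k^N\theta$ and $A_k^{-N}T_k^{-1}R_k\theta$. Therefore
\begin{equation}\label{middle}
\parbox{0.85\textwidth}{the steps of a round between the indices $N$ and $k-N$ are
as close to $g$ as we wish, uniformly in $\theta$, when $N$ and then $k$ are
large.}
\end{equation}

\subsection{Polynomial perturbations}\label{pol}
A \emph{polynomial field} is a finite sum $X_\theta(z)=\sum\chi_i(\theta)Y_i(z)$,
where the $\chi_i$ are trigonometric polynomials and the $Y_i$ are polynomial
vector fields tangent to $S^2$. Let $F_X$ be the skew product with fibre maps
$f_\theta\circ\exp X_\theta$. A \emph{small perturbation} is a finite succession
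of moves $F\mapsto F_X$, in each of which $X$ can be taken arbitrarily small
within a finite-dimensional space of polynomial fields. Such fields are entire. So
if $f$ is holomorphic on a neighbourhood of $\T\times S^2$ in the product of
$\C/\Z$ with the complex quadric, a small perturbation is uniformly small on any
given relatively compact smaller neighbourhood.

We have $u(\theta)=\lim_n g_{-1}\circ\dots\circ g_{-n}(o^+)$, and similarly for
$s$. All but finitely many factors are uniform contractions, also for small
complex $X$ and complex $\theta$ near a given phase. So $u$ and $s$ are analytic
in $(\theta,X)$. Near a critical phase $\varphi$ we put
\[
\Delta(\theta)=u(\theta)-s(\theta)\in\C,
\]
using a positively oriented chart about $u(\varphi)$.

\begin{lemma}\label{control}
Let $\varphi\in G$ be critical.
\begin{enumerate}
\item On a suitable finite-dimensional space of polynomial fields, the map
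$X\mapsto(\Delta(\varphi),\Delta'(\varphi),\mu^+,\mu^-)\in\C^4$ is a submersion at
$0$.
\item Let $\theta\in G$, let $Y_1,\dots,Y_l$ be polynomial vector fields on $S^2$,
and let $\eta>0$. Assume either that $\theta$ is not on the orbit of $\varphi$, or
that $\theta=\varphi$ and all $Y_i$ vanish at $u(\varphi)$. Then there is a smooth
family $X(t)$ in a finite-dimensional space, defined for small $t\in\R^l$, with
$X(0)=0$, along which $\varphi$ stays critical, and such that
\[
\|\partial_{t_i}X_\theta-Y_i\|_{C^3}\le\eta,\qquad
\|\partial_{t_i}X_{b^j\theta}\|_{C^3}\le\eta\quad(j\ne0).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A non-periodic orbit accumulates only on $P$. So for $\delta>0$ there is a
trigonometric polynomial $\chi$, vanishing on $P$, with a prescribed $1$-jet at a
given phase, and with $|\chi|+|\chi'|\le\delta$ on the rest of its orbit and on
any one other orbit.

The point $u(\theta)$ depends only on the fibres $b^j\theta$ with $j<0$. The point
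$s(\theta)$ is the image under $\exp(-X_\theta)$ of a point that depends only on
the fibres with $j>0$. The variations of these two points, and of their
$\theta$-derivatives, are series in the $1$-jets of $X$ along the orbit, with
exponentially decreasing coefficients.

(1) Take $X=\chi Y$, with $\chi$ as above at $\varphi$. Then $\mu^\pm$ do not
change. For the jet $(1,0)$, the variation of $\Delta(\varphi)$ is
$Y(u(\varphi))+O(\delta)$. For the jet $(0,1)$, it is $O(\delta)$, and the
variation of $\Delta'(\varphi)$ is $Y(u(\varphi))+O(\delta)$. So for small
$\delta$ we reach all of $\C^2\times\{0\}$. Next take $\chi$ equal to $1$ at
$\theta_*$ and to $0$ on the rest of $P$. Let $Y$ vanish at $o^\pm$, with
derivative there equal to multiplication by $t^\pm\in\C$. Then $g$ becomes
$g\circ\exp Y$ and $\mu^\pm$ becomes $\mu^\pm e^{t^\pm}$.

(2) Fix a plane of fields on which $X\mapsto\Delta(\varphi)$ is a local
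diffeomorphism. Take $\chi$ as above, with $\chi(\theta)=1$, and small also on the
orbit of $\varphi$ if that is a different orbit. The variation of
$\Delta(\varphi)$ in the directions $\chi Y_i$ is $O(\delta)$. By the implicit
function theorem there is $X'(t)$ in the plane, with derivative $O(\delta)$, such
that $X(t)=\chi\sum t_iY_i+X'(t)$ keeps $\varphi$ critical. Take $\delta$ small.
\end{proof}

\subsection{Stable and unstable laminations}\label{lam}
Each point of $W^s(\theta)$ has a unique direction that is contracted in the
future, and each point of $W^u(\theta)$ has one that is contracted in the past. A
point together with its direction is a \emph{line element}; it belongs to the
three-dimensional manifold $\mathbb P(TS^2)$. A regular phase is
\emph{transverse} if the two directions differ at every point of
$W^s(\theta)\cap W^u(\theta)$.

For $N\ge n_0$, let $W^s_N(\theta)$ be the set of points with $z_n\in Z$ for all
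$n\ge N$, and define $W^u_N(\theta)$ symmetrically.

\begin{lemma}\label{net}
There is $\beta<1/2$ with the following property. Fix $\theta\in G$ and $N$. For
each $\varepsilon>0$ there are $O(\varepsilon^{-1-\beta})$ line elements
$\xi_a(X)$, defined for all small $X$, such that every line element of
$W^s_N(\theta)$ for $F_X$ is within $\varepsilon$ of one of them. Each $\xi_a(X)$
is the image under $\exp(-X_\theta)$ of a Lipschitz function of
$(X_{b^j\theta})_{j>0}$, for the supremum of the $C^3$ norms. The constants and
the range of $X$ do not depend on $\varepsilon$ or $a$.

The same holds for $W^u_N(\theta)$, with $j<0$ and without the factor
$\exp(-X_\theta)$.
\end{lemma}

\begin{proof}
Choose $H'>H$ and $\lambda'<\lambda$ with $\beta=H'/\lambda'<1/2$, and a metric
adapted to $\Lambda$. Fix a small $\rho>0$. There is $N'$, independent of small
$X$, such that for $z\in W^s_N(\theta)$ the sequence $(z_n)_{n\ge N'}$ is a fine
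pseudo-orbit of the unperturbed map $g$ close to $\Lambda$. It is therefore
$\rho$-shadowed by the orbit of some $x\in\Lambda$.

Apply the Hadamard--Perron theorem \cite[Theorem~6.2.8]{KH} to the maps
$(g_n)_{n\ge N'}$, in charts along the orbit of $x$. It shows that the points
following this orbit lie on a graph $\gamma_x$ over an interval of $E^s_x$, whose
length is fixed and can be taken much larger than $\rho$. The sequence of these
graphs along the orbit is the fixed point of the backward graph transform, which
preserves a uniform $C^2$ bound. If $\delta_0$ and $\delta_1$ are the distances
between the values and between the slopes of two such graphs, one step of the
transform gives
\[
\delta_0^{\rm new}\le e^{-\lambda'}\delta_0,\qquad
\delta_1^{\rm new}\le e^{-2\lambda'}\delta_1+O(\delta_0).
\]
So the transform is a contraction for a norm equivalent to the $C^1$ norm. It is
also Lipschitz in the maps $g_n$ for the $C^2$ norm. Hence the line element of
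$\gamma_x$ at a given abscissa is a Lipschitz function of these maps.

The same inequalities show the following. If the orbits of $x$ and $x'$ stay
$\rho$-close for $n$ steps, the line element of $z_{N'}$ is within
$O(e^{-\lambda'n})$ of a line element of $\gamma_{x'}$. Choose $n$ with
$e^{-\lambda'n}$ comparable to $\varepsilon$. Let $x'$ run through an
$(n,\rho)$-spanning subset of $\Lambda$ with
$O(e^{H'n})=O(\varepsilon^{-\beta})$ points, and take $O(1/\varepsilon)$ equally
spaced abscissas on each graph. Pulling back from index $N'$ to index $0$ only
changes the constants.
\end{proof}

The same count, applied to $g$ itself, shows that the stable and unstable sets of
$\Lambda$ have dimension at most $1+\beta$. So both basins of $g$ are dense.
Covering $\Lambda$ by two-sided Bowen balls gives $\dim\Lambda\le2\beta<1$, so
$\Lambda$ contains no arc. Consequently the stable manifold of any periodic point
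of $\Lambda$ meets the backward basin of $o^-$, and its unstable manifold meets
the basin of $o^+$.

\begin{lemma}\label{generic}
Let $\varphi\in G$ be critical, and let $\theta\in G$ lie on another orbit. By a
small perturbation keeping $\varphi$ critical, $\theta$ can be made regular and
transverse.
\end{lemma}

\begin{proof}
Choose $Y_1,\dots,Y_l$ spanning all $1$-jets of vector fields at every point of
$S^2$, and use families as in Lemma~\ref{control}(2). Along such a family,
$u(\theta)$ and the unstable elements of Lemma~\ref{net} are $O(\eta)$-Lipschitz
in $t$. The point $s(\theta)$ and the stable elements move by
$\exp(-\sum t_iY_i)$, up to an $O(\eta)$-Lipschitz error. The action of these
exponentials on a point, or on a line element, is a submersion in $t$, uniformly
over all points and line elements. Take $\eta$ small, once $N$ is known, and let
$t$ range in a small ball. By Fubini's theorem, a given stable point and a given
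unstable point are $O(\varepsilon)$-close only on a set of parameters of measure
$O(\varepsilon^2)$. For line elements the measure is $O(\varepsilon^3)$.

First arrange that $u(\theta)\ne s(\theta)$. Points near $u(\theta)$ then leave
$D^-$ in bounded time. So near $u(\theta)$ the complement of $B^+(\theta)$ lies in
$W^s_N(\theta)$ for a fixed $N$. The parameters with $u(\theta)\notin B^+(\theta)$
have measure $O(\varepsilon^{-1-\beta}\varepsilon^2)$ for every $\varepsilon$,
hence measure zero. So we can obtain the open condition
$u(\theta)\in B^+(\theta)$, and then likewise $s(\theta)\in B^-(\theta)$.

Now $W^s(\theta)\cap W^u(\theta)=S^2\setminus(B^+(\theta)\cup B^-(\theta))$ stays
away from $u(\theta)$ and $s(\theta)$. So it lies in
$W^s_N(\theta)\cap W^u_N(\theta)$ for a fixed $N$, also after perturbation. In a
new family, the parameters giving a tangency have measure
$O(\varepsilon^{-2-2\beta}\varepsilon^3)$. This tends to $0$ with $\varepsilon$,
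because $\beta<1/2$.
\end{proof}

\subsection{Aiming from a critical phase}\label{aimsec}
We use an elementary estimate on products of matrices acting on $\R^2=\C$. Let $t$
range in a small closed ball. Let $M(t)$ be conjugate to multiplication by
$\mu(t)$, through a positively oriented linear map continuous in $t$. Let
$M_1(t),\dots,M_n(t)$ be continuous, each staying close to one of finitely many
fixed matrices of positive determinant. Assume that for every $\varepsilon>0$, all
but $O_\varepsilon(1)$ of them are uniformly $\varepsilon$-close to $M(t)$. Let
$v(t)$ be continuous with values in a fixed closed disc not containing $0$. Then
$v_n(t)=M_n(t)\cdots M_1(t)v(t)$ satisfies
\begin{equation}\label{wind}
\log|v_n(0)|=n\log|\mu(0)|+o(n),\qquad
\log\frac{v_n(t)}{v_n(0)}=n\log\frac{\mu(t)}{\mu(0)}+o(n),
\end{equation}
uniformly in $t$, for the continuous branches that vanish at $t=0$. To see this,
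pass to the coordinate in which $M(t)$ is multiplication by $\mu(t)$, and add the
logarithms of the ratios of successive vectors. All but $O_\varepsilon(1)$ ratios
equal $\mu(t)(1+O(\varepsilon))$, and each of the others contributes a bounded
amount.

Let $\varphi\in G$ be critical. By Lemma~\ref{control}(1) there is a family of
perturbations, indexed by $t$ in a small closed disc of $\C$, along which
\begin{equation}\label{fam}
\text{$\varphi$ stays critical,\qquad $\mu^+$ is constant,\qquad
$\mu^-(t)=\mu^-(0)e^t$.}
\end{equation}

\begin{lemma}\label{aim}
Consider the family \eqref{fam}. Let $m\ge1$ and $\theta_j\to\varphi$. Let
$w_j(t)\in\C\setminus\{0\}$ be continuous functions with
\[
L_j:=-\log|w_j(0)|\to\infty,\qquad
\log\bigl(w_j(t)/w_j(0)\bigr)=o(L_j)\ \text{ uniformly in $t$.}
\]
For large multiples $n$ of $m$, let $a_n(t)$ be continuous, with values in a fixed
small closed disc in $D^-$ that does not contain the source. Then there are
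$t_j\to0$ and multiples $n_j\to\infty$ of $m$ such that, for large $j$ and for the
parameter $t_j$, the point $s(\theta_j)+w_j(t_j)$ over $\theta_j$ has position
$a_{n_j}(t_j)$ at index $n_j$.
\end{lemma}

\begin{proof}
Let $s(\theta_j)+v_n(t)$ be the point over $\theta_j$ whose position at index $n$
is $a_n(t)$. Between the indices $n_0$ and $n$, its positions and those of
$s(\theta_j)$ lie in $D^-$. At each backward step their difference is multiplied
by an average of $Dg_i^{-1}$ over a segment. Except near the two ends, this
average is as close as we wish to $Dg(o^-)^{-1}$. So \eqref{wind} applies with
$\mu=1/\mu^-$.

Choose a multiple $n=n_j$ of $m$ with $n\log|\mu^-(0)|=L_j+O(1)$. Take the branch
of $\log(w_j(t)/v_n(t))$ whose imaginary part at $t=0$ is in $[0,2\pi)$. Then
\[
\frac1n\log\frac{w_j(t)}{v_n(t)}\longrightarrow t
\]
uniformly. By Brouwer's theorem the left side has a zero $t_j\to0$.
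\end{proof}

The lemma also holds with time reversed, the roles of $(s,D^-,\mu^-)$ and
$(u,D^+,1/\mu^+)$ being exchanged.

\section{Construction of minimal diffeomorphisms: proof of
Theorems~\ref{main} and~\ref{dims}}

The first two subsections prove the following inductive step. The third passes to
the limit.

\begin{proposition}\label{step}
Let $F\in\K$ lie over $b_{\alpha(r)}$, let $\mathcal U$ be a finite family of open
sets that meet $P\times S^2$, and let $\varepsilon>0$. For arbitrarily large $k$
there is $F'\in\K$ over $b_k$ such that
\begin{enumerate}
\item the fibre maps of $F'$ are a small perturbation of those of $F$;
\item $|\htop(F')-\htop(F)|<\varepsilon$;
\item for some $y\in\T$, the $F'$-orbit of every point of $\{y\}\times S^2$ meets
every $U\in\mathcal U$.
\end{enumerate}
\end{proposition}

\subsection{Preparation of the fibre maps}
We first make three choices that are not affected by small perturbations.

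By spectral decomposition, there are $m\ge1$ and a mixing basic set
$\Lambda_0\subset\Lambda$ of $g^m$, of entropy $mH$, containing a fixed point
$o^0$ of $g^m$. Passing to a subsequence, assume that $k\equiv\ell\pmod m$ for a
fixed $\ell$.

Assume also that the closures of $O(r_k)\cap G_k$ converge to a set $S$.

The absorbing phases form a non-empty open invariant set, so they contain an
interval of $J\setminus\Fix R$. Apply Lemma~\ref{lav}(3) to two nearby points of
this interval. Along a further subsequence, one of them, say $y$, has the
following property: the closures of its $R_k$-orbits converge to a set $S'$, and
$S'$ is disjoint from $S$ in the component of $J\setminus\Fix R$ adjacent to
$x_*$.

\begin{lemma}\label{prep}
After a small perturbation of $F$, the phase $y$ is still absorbing and the
following hold.
\begin{itemize}
\item[(a)] For each $U\in\mathcal U$ there are $\varphi^\pm\in S'\cap J$, with
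$\varphi^-<y<\varphi^+$, such that the orbits of $(\varphi^+,u(\varphi^+))$ and
$(\varphi^-,s(\varphi^-))$ meet $U$.
\item[(b)] There is a point $z^0$ over $x_*$, with distinct stable and unstable
directions, such that $z^0_{jm}\to o^0$ and $z^0_{-\ell-jm}\to o^0$ as
$j\to\infty$.
\item[(c)] There is a critical phase $\varphi_c\in S\setminus S'$.
\item[(d)] All phases of the compact set $\Sigma=(S\cup S')\setminus\{\varphi_c\}$
are regular, and $x_*$ is transverse.
\end{itemize}
\end{lemma}

\begin{proof}
We obtain the properties in this order. Conditions (a) and (b) are open, so they
survive the later perturbations. The phase $x_*$ stays critical until we reach
(c).

(a) By Lemma~\ref{control}(1) we may assume that $\Delta'(x_*)\ne0$. Then
$\varphi=Ax_*$ is also critical, with $\Delta'(\varphi)\ne0$. The orbit of $U$
meets the fibre over $\theta_*$ in a non-empty open $g$-invariant set, and the
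backward basin of $o^-$ is dense. So there are
$a\in\inte D^-\setminus\{o^-\}$ and $i\in\Z$ with $F^i(\theta_*,a)\in U$.

By Lemma~\ref{lav}(2) there are points $\theta_j\in S'\cap J$ increasing to
$\varphi$. Apply Lemma~\ref{aim} with $a_n=a$ and
\[
w_j(t)=\Delta(\theta_j)=(\theta_j-\varphi)\bigl(\Delta'(\varphi)+o(1)\bigr).
\]
Here $\log(w_j(t)/w_j(0))$ is bounded. For the parameter $t_j$, the orbit of
$(\theta_j,u(\theta_j))$ contains the point $(b^{\tau(n_j)}\theta_j,a)$, which
tends to $(\theta_*,a)$. So this orbit meets $U$ for large $j$, and we take
$\varphi^+=\theta_j$. Reversing time and working near $x_*$ gives $\varphi^-$.
Repeat for each $U$.

(b) Choose a point of $\inte D^-$ on the stable manifold of $o^0$ for $g^m$, and a
point of $\inte D^+$ on its unstable manifold. Use the family \eqref{fam} with
$\varphi=x_*$. By the Hadamard--Perron theorem, for large $n\equiv0\pmod m$ there
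is a position $a_n(t)$ at index $n$, close to the first point and continuous in
$t$, whose later positions at indices divisible by $m$ tend to $o^0$. Similarly,
for large $j$ there is a position at index $-\ell-jm$, close to the second point,
with the required behaviour in the past. Let $u(x_*)+w_j(t)$ be its image at index
$0$. Since $\mu^+$ is constant, \eqref{wind} shows that $w_j$ satisfies the
hypothesis of Lemma~\ref{aim}. Apply that lemma with $\theta_j=x_*$. As
$u(x_*)=s(x_*)$, we obtain a point $z^0\ne u(x_*)$ with both required limits.

Suppose that its two directions coincide. Choose $Y_1,Y_2,Y_3$ vanishing at
$u(x_*)$ and moving this line element in three independent directions, and apply
Lemma~\ref{control}(2). Continue the stable and the unstable line element on their
own leaves, at fixed abscissas, as in the proof of Lemma~\ref{net}. Their
difference, as a function of $t\in\R^3$, is a local diffeomorphism plus an
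$O(\eta)$-Lipschitz map. For small $\eta$ it is therefore open at $0$. So we can
keep the base points equal and make the directions different.

(c) Points of $S\setminus S'$ accumulate at $x_*$. By Lemma~\ref{control}(1) and
the implicit function theorem, any phase close enough to $x_*$ can be made
critical by a perturbation that tends to $0$ with its distance to $x_*$.

(d) By Lemma~\ref{lav}, the set $S\cup S'$ accumulates only on the finite set
$\Fix R\cap\bar J$, which does not contain $\varphi_c$. So $\Sigma$ is compact. It
misses the orbit of $\varphi_c$, since that orbit meets $\bar J$ only once. Apply
Lemma~\ref{generic} to the points of $\Fix R\cap\bar J$, one after the other.
Regularity is open, so only finitely many phases of $\Sigma$ remain, and we treat
them in the same way. Finally apply the lemma once more to make $x_*$ transverse.
\end{proof}

From now on $F$ denotes this perturbed map. By \eqref{ent} its entropy has not
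changed.

\subsection{Change of the base map}
By Lemma~\ref{control}(1) there is a family of perturbations of $F$, indexed by
$t=(t_0,t_+,t_-)$ in a small closed ball of $\C\times\R\times\R$, with
\[
\Delta(\varphi_c)=t_0,\qquad \mu^\pm(t)=\mu^\pm(0)e^{it_\pm}.
\]
Let $F_{k,t}$ be the skew product with these fibre maps and with base map $b_k$.
We show that $F'=F_{k,t_k}$ works, for large $k$ and suitable $t_k\to0$.

\medskip
\noindent{\bf The new sink and source.}
Let $\theta$ be regular. The image of $D^+$ from index $-N$ to index $0$ shrinks
to $u(\theta)\in B^+(\theta)$ as $N\to\infty$. So for large $N$ the passage from
index $-N$ to index $N$ sends $D^+$ into $\inte D^+$, and likewise its inverse
sends $D^-$ into $\inte D^-$. By compactness, one value $N=N_1$ works for
$F_{k,t}$ at all visits in a neighbourhood of $\Sigma$, for all large $k$ and all
$t$ in a fixed smaller ball. By \eqref{middle} we may assume that the other
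$k-2N_1$ steps of each round contract $D^+$ uniformly into itself, and that their
inverses do the same with $D^-$. Hence
\begin{equation}\label{trap}
\parbox{0.85\textwidth}{across a visit near $\Sigma$, the map from index $N_1$ of
one round to index $N_1$ of the next contracts $D^+$ into itself, by a factor
exponentially small in $k$; the symmetric statement holds for $D^-$ in backward
time.}
\end{equation}
Let $g^{(k)}$ be the return map of $F_{k,t}$ to the fibre over $x_k$. Since
$x_k\to x_*\in\Sigma$, it has a hyperbolic sink and a hyperbolic source, which lie
in $D^+$ and $D^-$ between the indices $N_1$ and $k-N_1$. Denote by $u_k$ and
$s_k$ the functions $u$ and $s$ attached to them.

\medskip
\noindent{\bf The new critical orbit and the eigenvalues.}
There are points $c_k\in O(r_k)\cap G_k$ with $c_k\to\varphi_c$. Since
$R\varphi_c\ne\varphi_c$, all other points of $O(r_k)\cap G_k$ are near $\Sigma$
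for large $k$. By \eqref{trap}, exactly one orbit over $c_k$ lies in $D^+$ between
the indices $N_1$ and $k-N_1$ of every round before $c_k$, and it depends
continuously on $t$. The maps of these rounds are uniform contractions of $D^+$,
and they converge in the past to that of the periodic orbit. So this orbit comes
from the new sink: it is the orbit of $u_k(c_k)$. For each fixed $N\ge N_1$ and
large $k$, its position at index $-N$ is in $D^+$. Hence
$u_k(c_k)\to u(\varphi_c)$ uniformly in $t$. The same holds for $s$, so
\[
u_k(c_k)-s_k(c_k)\longrightarrow t_0\quad\text{uniformly in $t$.}
\]

Let $M_k^\pm(t)$ be the derivative of the return map at the new sink or source,
based at index $N_1$. In its polar decomposition, let $\Theta_k^\pm(t)$ be a
continuous choice of the rotation angle. For any vector $v\ne0$, this angle
differs from the angle between $v$ and $M_k^\pm(t)v$ by less than $\pi/2$. So
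\eqref{middle} and \eqref{wind} give
$\Theta_k^\pm(t)-\Theta_k^\pm(0)=kt_\pm+o(k)$. Choose
$\omega_k^\pm\in\pi/2+\pi\Z$ within $\pi$ of $\Theta^\pm_k(0)$. The continuous maps
\[
t\longmapsto\Bigl(u_k(c_k)-s_k(c_k),\
\frac{\Theta_k^+(t)-\omega_k^+}{k},\ \frac{\Theta_k^-(t)-\omega_k^-}{k}\Bigr)
\]
converge uniformly to the identity. By Brouwer's theorem they have zeros
$t_k\to0$. Put $F_k=F_{k,t_k}$, so that $F_k\to F$. For $F_k$ the orbit $O(r_k)$
is critical. The matrices $M_k^\pm(t_k)$ have trace zero and positive determinant,
so their eigenvalues are not real.

\medskip
\noindent{\bf Hyperbolicity.}
Let $\Lambda_k$ be the complement of the two basins of $g^{(k)}$. By
\eqref{trap}, its orbits lie in $Z$ between the indices $N_1$ and $k-N_1$ of every
round. This has two consequences. First, the sets $\Lambda_k$ accumulate only on
the compact set
\[
K=S^2\setminus(B^+(x_*)\cup B^-(x_*))=W^s(x_*)\cap W^u(x_*).
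\]
Second, by \eqref{middle}, their orbits lie in any given neighbourhood $V$ of
$\Lambda$ between the indices $N$ and $k-N$, when $N$ and then $k$ are large.

Fix $\lambda'\in(2H,\lambda)$. Choose $V$, an adapted metric and cone fields
$C^u,C^s$ on $V$ such that every map near $g$ strictly preserves $C^u$ and expands
its vectors by $e^{\lambda'}$, and its inverse does the same with $C^s$. Consider
the $F$-orbits of points of $K$. As $N\to\infty$, the image of $C^u$ from index
$-N$ to index $0$ shrinks uniformly to the unstable direction. The preimage of the
complement of $\inte C^u$, from index $N$ to index $0$, shrinks uniformly to the
stable direction. Since $x_*$ is transverse, for some large $N$ the passage from
$-N$ to $N$ sends $C^u$ strictly into $C^u$. Likewise its inverse sends $C^s$
strictly into $C^s$.

With $N$ fixed, these inclusions persist for $F_k$ on $\Lambda_k$. So a full round
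preserves the cones and expands them by at least a constant times $e^{k\lambda'}$.
By the cone criterion \cite[Corollary~6.4.8]{KH}, $\Lambda_k$ is hyperbolic with
one-dimensional bundles, and with rate
\begin{equation}\label{rate}
\lambda_k\ge k\lambda'-O(1).
\end{equation}

\medskip
\noindent{\bf Entropy.}
We use the shadowing lemma for sequences of maps \cite{CLP} in the following form.
Suppose that the maps have uniform $C^2$ bounds, and that a $\delta$-pseudo-orbit
carries a uniformly hyperbolic splitting which is invariant up to a small error.
Then, for small $\delta$, a true orbit stays within $O(\delta)$ of it.

Let $\rho$ be a small expansivity constant of $\Lambda$, and let $\delta>0$ be
much smaller. By (b), choose large $N\equiv0$ and $N'\equiv\ell\pmod m$ such that
$z^0_N$ and $z^0_{-N'}$ are $\delta$-close to $o^0$. Then $k-N-N'$ is a multiple
of $m$. Since $\Lambda_0$ is a mixing basic set of $g^m$, there are
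$e^{kH-o(k)}$ pairwise $\rho$-separated $g$-orbit segments in $\Lambda$ of length
$k-N-N'$ that start and end $\delta$-close to $o^0$.

Concatenate any sequence of these segments, inserting $(z^0_n)_{-N'\le n\le N}$
between consecutive ones. By \eqref{middle}, for large $k$ this is an
$O(\delta)$-pseudo-orbit of $F_k$ over the periodic orbit of $x_k$. The orbit of
$z^0$ has a hyperbolic splitting, because its stable and unstable directions
differ. This splitting converges in both time directions to that of the orbit of
$o^0$. So the shadowing lemma applies, with constants independent of $\delta$,
$N$, $N'$ and $k$. Different choices of segments give $\rho/2$-separated orbits.
Therefore
\[
\htop(F_k)\ge\frac{kH-o(k)}{Q_k}\longrightarrow\frac Hq=\htop(F).
\]
With \eqref{usc} we get $\htop(F_k)\to\htop(F)$, which is (2). It also follows
that $\htop(g^{(k)})=Q_k\htop(F_k)=kH+o(k)$. By \eqref{rate},
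$0<2\htop(g^{(k)})<\lambda_k$ for large $k$. So $g^{(k)}$ is admissible.

\medskip
\noindent{\bf The fibre over $y$.}
Since $y$ is absorbing for $F$, we can write $S^2=K^+\cup K^-$ with compact sets
$K^\pm\subset B^\pm(y)$. For large $k$, all visits of the $b_k$-orbit of $y$ are
near $S'\subset\Sigma$.

Under $F_k$, the set $K^+$ enters $D^+$ at an index independent of $k$. By
\eqref{trap} it then lies in $D^+$ between the indices $N_1$ and $k-N_1$ of all
later rounds, and it converges to the new sink. Let $U\in\mathcal U$, and let
$\varphi^+$ be as in (a). Since $\varphi^+\in S'$ and $\varphi^+>y$, one of the
later visits tends to $\varphi^+$ as $k\to\infty$. At that visit the image of
$K^+$ tends to $u(\varphi^+)$, by the argument used for $u_k(c_k)$. A fixed
iterate of $F$ sends $(\varphi^+,u(\varphi^+))$ into $U$. So for large $k$ the
$F_k$-orbit of every point of $\{y\}\times K^+$ meets $U$.

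Symmetrically, the orbit of every point of $\{y\}\times K^-$ comes from the new
source, passes near $(\varphi^-,s(\varphi^-))$, and meets $U$. Hence $y$ is
absorbing for $F_k$ and (3) holds. Thus $F_k\in\K$, and Proposition~\ref{step} is
proved.\qed

\subsection{Proofs of Theorems~\ref{main} and~\ref{dims}}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $(U_i)_{i\ge0}$ be a basis of non-empty open sets of $\T\times S^2$. Fix a
decreasing sequence of complex neighbourhoods of $\T\times S^2$ on which $F$ is
holomorphic, each relatively compact in the previous one, and all containing a
fixed neighbourhood $\mathcal W$.

Put $F^{(0)}=F$. Given $F^{(n)}\in\K$, with parameter $\alpha_n$ and periodic base
orbit $P_n$, let $\mathcal U_n$ consist of the sets $U_i$, $i\le n$, that meet
$P_n\times S^2$. Let $F^{(n+1)}$ be given by Proposition~\ref{step} for this
family, with entropy error less than $2^{-n-1}\varepsilon$. By (3) and
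compactness, there are an open arc $I_n$ and a neighbourhood $\mathcal V_n$ of
$F^{(n+1)}$ such that, for every diffeomorphism in $\mathcal V_n$, every orbit
meeting $I_n\times S^2$ meets every member of $\mathcal U_n$.

Each step can be taken as small as we wish on the next complex neighbourhood. So
we may arrange that $F^{(n)}$ converges uniformly on $\mathcal W$ to an analytic
skew product $F_\infty$, which is as close to $F$ as required and lies in every
$\mathcal V_n$. We may also arrange that its base map has irrational rotation
number. Indeed, as $\alpha$ decreases to $\alpha_n$, the number $\rot(\alpha)$
tends to $\rot(\alpha_n)$ and is strictly larger. So on a short interval
$(\alpha_n,\alpha_n+\delta_n]$ it avoids the $n$-th term of an enumeration of
$\mathbb Q$, and we keep all later parameters in this interval. By Denjoy's
theorem the base map of $F_\infty$ is minimal.

Fix $i$. Finitely many iterates of the projection of $U_i$ under this base map
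cover $\T$. The same is true for $b_{\alpha_n}$ with $n$ large. So $U_i$ meets
$P_n\times S^2$, and $U_i\in\mathcal U_n$ for some $n$. Every orbit of $F_\infty$
meets $I_n\times S^2$, and hence meets $U_i$. Thus $F_\infty$ is minimal.

The convergence $F^{(n)}\to F_\infty$ holds in the $C^\infty$ topology. So
\eqref{usc} gives
\[
\htop(F_\infty)\ge\limsup_n\htop(F^{(n)})\ge\htop(F)-\varepsilon .
\]
It also gives $\htop(F_\infty)\le\htop(F)+\varepsilon$ if $F_\infty$ is close
enough to $F$. The last assertion follows from the examples of Section~\ref{ex}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dims}]
Theorem~\ref{main} gives diffeomorphisms in dimension three. The product of a
minimal homeomorphism with the rotation by $\gamma$ is minimal unless
$e^{2\pi ij\gamma}$ is an eigenvalue with a continuous eigenfunction for some
$j\ne0$ \cite{Pa}. This excludes only countably many $\gamma$, and the product has
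the same entropy. By induction we get examples on $\T^{d-2}\times S^2$ for all
$d\ge3$. Their suspensions are analytic minimal flows of positive entropy, in all
dimensions at least four.

Conversely, circle diffeomorphisms have zero entropy, and an analytic surface
diffeomorphism of positive entropy has a periodic point \cite{Ka}. Flows in
dimension at most two have zero entropy \cite{Y1}. A $C^\infty$ flow of positive
entropy without fixed points on a closed three-manifold has a closed orbit
\cite{LS}, so it is not minimal.
\end{proof}

\end{document}
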